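# Curvature motion of flux tubes and monopoles without self-duality: a localized energy approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** The time-dependent Ginzburg–Landau equations predict that thin magnetic flux tubes in a superconductor move by their curvature. To our knowledge, for a fixed Ginzburg–Landau parameter this has been proved only at the self-dual value. We prove it for every value of the parameter, every winding number and every dimension, as long as the mean curvature flow is smooth. The result is a special case of a stability estimate for Yang–Mills–Higgs gradient flows with any compact connected gauge group. It also covers non-abelian strings in three dimensions and, while the gauge flow stays smooth, monopoles, which move by mean curvature in codimension three. Following Laux and Yip, we localize the energy with the squared distance to the smooth flow and close a Gronwall argument by an integrated inequality with a sharp constant. Here this inequality bounds the energy of each cross-section from below. It comes from a competitor built out of the past of the solution.

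## 1 Introduction

### 1.1 Motivation

The state of a superconductor consists of a complex order parameter $u$ and a magnetic potential $A$. With $\nabla_A=\nabla-iA$ and $F=dA$, its energy is

$$\int \frac12|\nabla_Au|^2+\frac{\varepsilon^2}{2}|F|^2+\frac{\lambda}{8\varepsilon^2}(1-|u|^2)^2\,dx. \tag{1.1}$$

Here $\varepsilon$ is the penetration depth. The material is of type I if $\lambda<1$ and of type II if $\lambda>1$. The gradient flow of (1.1) is the Gor'kov–Eliashberg system [7], in the normalization of [8, 15]:

$$\partial_tu=\Delta_Au+\frac{\lambda}{2\varepsilon^2}(1-|u|^2)u,\qquad \varepsilon^2\partial_tA=-\varepsilon^2d^*F+\langle iu,\nabla_Au\rangle. \tag{1.2}$$

In three dimensions the magnetic field is confined to tubes of width $\varepsilon$, whose energy is proportional to their length. One therefore expects the tubes to follow curve-shortening flow as $\varepsilon\to0$; see [3] for formal asymptotics. Proofs are available for the model without a magnetic field [14, 11, 2] and for the self-dual value $\lambda=1$ [15]. The case $\lambda\neq1$ has remained open. So has the corresponding question for non-abelian Higgs models, whose defects include monopoles of codimension three.

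This paper treats all these models by one argument, in the regime where the limiting flow is smooth.

### 1.2 Idea of proof

Our starting point is the analysis of thresholding in codimension two by Laux and Yip [13], which builds on Lin [14]. One weights the energy with the squared distance $d^2$ to a smooth mean curvature flow $\Gamma_t$ and looks for a Gronwall inequality. In the time derivative, two terms appear that do not carry the weight $d^2$. For Lin's equation they can be compared pointwise. Laux and Yip observed that an *integrated* comparison is enough, provided its constant is sharp.

For (1.2) the two terms add up to the discrepancy

$$\varepsilon^2|F|^2-\frac{\lambda}{4\varepsilon^2}(1-|u|^2)^2 .$$

By scaling, its integral over a planar vortex is zero. It can thus have a sign only if it vanishes identically, as it does for $\lambda=1$. This is why Huisken's monotonicity formula is available only in the self-dual case. We use a different integrated inequality:

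> the energy in each normal disc of $\Gamma_t$ is at least the tension $\sigma$, up to controlled errors.

Here $\sigma$ is the least energy of a cross-section with the given topological charge. Two observations make this work.

First, we follow the normal discs along a velocity field that moves them rigidly, and we divide the weight by the Jacobian of the normal coordinates. The normal part of the stress tensor, and with it the discrepancy, then drops out of the energy balance.

Second, we must know that the discs keep their charge. We do not define a charge at positive times. Instead we build a configuration on the whole normal space: the present state inside a sphere, then the history of the solution on that sphere, laid out radially, and finally the initial state. This configuration has the right charge because it is unchanged near infinity, so its energy is at least $\sigma$. The cost of the history is a small multiple of the dissipation plus terms that Gronwall's lemma can handle.

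### 1.3 Related work

Without a gauge field, convergence to smooth mean curvature flow is due to Lin [14] and Jerrard and Soner [11]. Convergence to Brakke flow is due to Ambrosio and Soner [1] and Bethuel, Orlandi and Smets [2].

The closest result is that of Parise, Pigati and Stern [15], who prove convergence of (1.2) to an integral Brakke flow for $\lambda=1$. Their theorem holds past singularities, which ours does not. It rests on a pointwise bound for the discrepancy, as does the stationary theory [17]. For $SU(2)$, the same authors prove $\Gamma$-convergence to the area functional in codimension three [16]. For $\lambda\ne1$, the dynamics of well-separated vortices in the plane was derived by Gustafson and Sigal [8]. Recent progress on neighboring problems includes multiphase Allen–Cahn systems [12] and Gross–Pitaevskii filaments [5].

Besides [13, 14], we borrow two ideas. Weighted energies in normal coordinates, combined with lower bounds on cross-sections, were used for wave equations by Jerrard [10] and by Czubak and Jerrard [4]. They monitor the charge through a vorticity functional. Completing the square in the dissipation with an extension of the mean curvature vector is familiar from the relative entropy method of Fischer, Laux and Simon [6]. The main new ingredient is Lemma 2.7, which needs no vorticity, no Bogomolny structure and no knowledge of the defect profile.

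### 1.4 Structure of the paper

Section 2 states the main result and the auxiliary statements, and Section 3 proves them. Section 4 treats the magnetic flux, pinning and Prasad–Sommerfield monopoles. The appendix constructs initial data and proves global smoothness of the gauge flow in the cases where we use it.

## 2 Mean curvature flow of strings and monopoles

Fix $k\in\{2,3\}$ and $n>k$. Let $G$ be a compact connected Lie group with an invariant inner product on its Lie algebra $\mathfrak g$, acting orthogonally on a Euclidean space $\mathbb E$. Let $W\colon\mathbb E\to[0,\infty)$ be smooth and $G$-invariant.

We assume that the vacuum manifold $\mathcal M=\{W=0\}$ is a single orbit, and that $W\ge c\operatorname{dist}^2(\cdot,\mathcal M)$ on a closed invariant tubular neighborhood $\mathcal M'$. The nearest point projection $\pi\colon\mathcal M'\to\mathcal M$ is smooth and equivariant.

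A *configuration* $U=(u,A)$ consists of a connection $A$ on a principal $G$-bundle and a section $u$ of the associated $\mathbb E$-bundle. In a trivialization,

$$\nabla_ju=\partial_ju+A_ju,\qquad F_{jl}=\partial_jA_l-\partial_lA_j+[A_j,A_l].$$

We put $|F|^2=\sum_{j<l}|F_{jl}|^2$ and otherwise sum over repeated indices. The energy density is

$$e=e_\varepsilon(U)=\varepsilon^{2-k}\Big(\frac12|\nabla_Au|^2+\frac{\varepsilon^2}2|F|^2+\frac1{\varepsilon^2}W(u)\Big).$$

We study its gradient flow on the flat torus $\mathbb T^n$:

$$\partial_tu=\nabla_j\nabla_ju-\varepsilon^{-2}W'(u),\qquad \varepsilon^2\partial_tA_l=\varepsilon^2\nabla_jF_{jl}-J_l, \tag{2.1}$$

where $\langle J_l,X\rangle=\langle\nabla_lu,Xu\rangle$ for $X\in\mathfrak g$. It is convenient to set

$$\dot U=\varepsilon^{1-k/2}\big(\partial_tu,(\varepsilon\partial_tA_l)_l\big),\qquad D_jU=\varepsilon^{1-k/2}\big(\nabla_ju,(\varepsilon F_{jl})_l\big),$$

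as well as $D_\xi U=\xi_jD_jU$ and $S_{ij}=\langle D_iU,D_jU\rangle$.

Fix a homotopy class $\alpha$ of maps $\mathbb S^{k-1}\to\mathcal M$. A configuration on a ball in $\mathbb R^k$ has *charge $\alpha$* on a centered sphere if $u\in\mathcal M'$ there and $\pi\circ u$ belongs to $\alpha$. Since $G$ is connected, this does not depend on the trivialization. Let $\mathcal C$ be the set of smooth configurations on $\mathbb R^k$ that have bounded $\nabla_Au$ and charge $\alpha$ on all large spheres. The *tension* is

$$\sigma=\inf_{U\in\mathcal C}\int_{\mathbb R^k}e_\varepsilon(U)\,dy. \tag{2.2}$$

By scaling it is independent of $\varepsilon$, and by Lemma 2.8 it is finite.

Call a configuration *piecewise smooth* if it is smooth up to finitely many concentric spheres, across which $u$ and the tangential part of $A$ are continuous. Then $du$ and $dA$ have no singular part, so mollifying near the spheres changes the energy arbitrarily little. We may therefore admit piecewise smooth configurations to $\mathcal C$ without changing $\sigma$.

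### 2.1 Main result

Let $\Gamma_t=\gamma_t(\Gamma_0)$, $t\in[0,T]$, be a smooth flow of closed embedded submanifolds of codimension $k$ in $\mathbb T^n$, with $\partial_t\gamma_t=H$, the mean curvature vector. Write $\mathcal H=\mathcal H^{n-k}$ and $d=\operatorname{dist}(\cdot,\Gamma_t)$.

Choose $r>0$ such that $\{d<4r\}$ is a tubular neighborhood for all $t$. Its points are written $x=p+y$ with $p\in\Gamma_t$ and $y\in N_p\Gamma_t$, and objects defined on $\Gamma_t$ are evaluated at $p$. The truncated squared distance is

$$\phi=\min\{d^2,r^2\}.$$

In the tube, let $e^\perp(x)$ be the energy density of the restriction of $U$ to the normal plane $p+N_p\Gamma_t$. For $\xi\in\mathbb R^n$ and $\tau\in T_p\Gamma_t$,

$$|D_\xi U|^2\le2e|\xi|^2,\qquad |D_\tau U|^2\le2(e-e^\perp)|\tau|^2. \tag{2.3}$$

**Definition 2.1 (Excess).** The energy of the cross-section at $p\in\Gamma_t$ is $\mu(p,t)=\int_{|y|<2r}e^\perp(p+y,t)\,dy$. The excess is

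$$\mathcal F(t)=\int\phi\,e\,dx+\int_{\{d<2r\}}(e-e^\perp)\,dx+\int_{\Gamma_t}|\mu-\sigma|\,d\mathcal H .$$

The three terms measure the energy away from $\Gamma_t$, the tilt, and the deviation from the tension.

**Definition 2.2.** Smooth initial data $U^0_\varepsilon$ are *well-prepared* if the following two conditions hold.

1. On $\{2r\le d\le3r\}$ we have $\varepsilon|\nabla_Au|\le M$ with $M$ independent of $\varepsilon$. Moreover, for every $p\in\Gamma_0$ and some isometry $N_p\Gamma_0\cong\mathbb R^k$, the data have charge $\alpha$ on the spheres of radius between $2r$ and $3r$.
2. As $\varepsilon\to0$, the measures $e_\varepsilon(U^0_\varepsilon)\,dx$ converge weakly to $\sigma\mathcal H|_{\Gamma_0}$.

**Theorem 2.3.** *Let $U_\varepsilon$, $0<\varepsilon\le r$, be smooth solutions of (2.1) on intervals $[0,T_\varepsilon]\subset[0,T]$ with well-prepared initial data. Then $\mathcal F(0)\to0$ as $\varepsilon\to0$, and*

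$$\mathcal F(t)\le C\mathcal F(0)\qquad\text{for all }t\le T_\varepsilon, \tag{2.4}$$

*with $C$ independent of $\varepsilon$. Once $\mathcal F(0)\le1$, we have for all $t\le T_\varepsilon$, all Lipschitz functions $\zeta$ and all $C^1$ matrix fields $B$*

$$\Big|\int\zeta\,e\,dx-\sigma\int_{\Gamma_t}\zeta\,d\mathcal H\Big|\le C\|\zeta\|_{C^{0,1}}\sqrt{\mathcal F(0)}, \tag{2.5}$$

$$\Big|\int_0^t\!\!\int B:(e\,\mathrm{Id}-S)\,dx\,ds-\sigma\int_0^t\!\!\int_{\Gamma_s}B:P\,d\mathcal H\,ds\Big|\le C\|B\|_{C^1}\sqrt{\mathcal F(0)}, \tag{2.6}$$

*where $P$ is the projection onto the tangent space of $\Gamma_s$.*

*Suppose that $W'(v)\cdot v\ge0$ for large $|v|$, and that $G$ is abelian or $n=3$. Then the solutions exist and are smooth for all times, so one can take $T_\varepsilon=T$. This is the case for (1.2) with any $\lambda>0$ and any $n\ge3$.*

### 2.2 Remarks about the main result

(1) System (1.2) corresponds to $k=2$, $G=U(1)$ and $W=\frac\lambda8(1-|u|^2)^2$. The charge is the winding number $N$, and Bogomolny's inequality gives $\sigma\ge\pi\min\{1,\lambda\}|N|$. The 't Hooft–Polyakov model corresponds to $k=3$, $G=SU(2)$, $\mathbb E=\mathfrak{su}(2)$ and the same $W$. Again $\sigma>0$ for nonzero degree. See [9] for both bounds.

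(2) We do not assume that the infimum in (2.2) is attained, or that minimizers are unique or nondegenerate. Multiply quantized tubes are included for both types of superconductor.

(3) Section 5.1 constructs well-prepared data for every link in a ball of $\mathbb T^3$, for every closed curve in a ball of $\mathbb T^4$, and more generally for every regular zero set. If (2.2) has a minimizer with exponentially decaying energy density, the construction gives $\mathcal F(0)=O(\varepsilon^2)$. The error in (2.5) is then $O(\varepsilon)$, the width of the tube.

(4) Estimate (2.6) says that the normal stress vanishes in the limit. Thus the equipartition of energy, which cannot be obtained from a pointwise inequality, is a consequence of the argument.

(5) The result has three limitations. It stops at the first singularity of $\Gamma_t$. It concerns the gradient flow (2.1), and not other ratios of the relaxation times of $u$ and $A$. Finally, for non-abelian $G$ and $n\ge4$, which includes monopoles, we do not exclude that the gauge flow blows up before time $T$. In that case the estimates hold up to the blow-up time.

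### 2.3 Main propositions and lemmas

Let $L_y$ be the shape operator of $\Gamma_t$ in the normal direction $y$, and put $g=\det(\mathrm{Id}-L_y)$. Then $dx=g\,dy\,d\mathcal H(p)$ in the tube. On $\Gamma_t$ we have $g=1$ and $\nabla g=-H$.

On $\{d\le2r\}$ we define a weight and a velocity field by

$$\eta=\frac{1+d^2}{g},\qquad V(p+y)=H(p)-\sum_i\big(\partial_{\tau_i}H(p)\cdot y\big)\tau_i, \tag{2.7}$$

where $(\tau_i)$ is an orthonormal basis of $T_p\Gamma_t$. We extend both smoothly to $\mathbb T^n\times[0,T]$, keeping $\eta>0$. The localized energy and the velocity relative to $V$ are

$$\mathcal E(t)=\int\eta\,e\,dx-\sigma\mathcal H(\Gamma_t),\qquad Z=\dot U+D_VU.$$

The topology of the data enters only through the following hypothesis.

**(C)** There is an integrable function $\beta$ on $\Gamma_0$ with this property. For each $p\in\Gamma_0$, the restriction of $U(0)$ to the normal disc of radius $2r$ at $p$, identified isometrically with $B_{2r}\subset\mathbb R^k$, extends to a member of $\mathcal C$ whose energy outside $B_r$ is at most $\beta(p)$.

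**Proposition 2.4 (Localized energy inequality).** *Let $U$ be a smooth solution of (2.1) on $[0,T']\subset[0,T]$ satisfying (C). Then for $t\le T'$,*

$$\mathcal F(t)+\int_0^t\!\!\int|Z|^2\,dx\,ds\le C\Big(\mathcal E(0)_++\int_{\Gamma_0}\beta\,d\mathcal H\Big),$$

*where $C$ depends only on $r$ and the flow $(\Gamma_t)$.*

The proof needs three lemmas. The first contains the two standard conservation laws.

**Lemma 2.5.** *Smooth solutions of (2.1) satisfy*

$$\partial_te=\partial_j\langle\dot U,D_jU\rangle-|\dot U|^2,\qquad \partial_jS_{ij}-\partial_ie=\langle\dot U,D_iU\rangle. \tag{2.8}$$

The second explains the choice (2.7).

**Lemma 2.6 (Rigid transport).** *There are linear isometries $R_t(p)\colon N_p\Gamma_0\to N_{\gamma_t(p)}\Gamma_t$ such that $t\mapsto\gamma_t(p)+R_t(p)y$ is an integral curve of $V$ whenever $|y|\le2r$. On $\{d\le2r\}$, for unit normal vectors $\nu,\nu'$ and unit tangent vectors $\tau$ at $p$,*

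$$\partial_t\eta+\operatorname{div}(\eta V)=-|H|^2\eta, \tag{2.9}$$

$$\nu'\cdot\partial_\nu V=0,\qquad|\tau\cdot\partial_\nu V+\nu\cdot\partial_\tau V|\le Cd, \tag{2.10}$$

$$|\eta V-\nabla\eta|\le Cd. \tag{2.11}$$

The third takes the place of the sharp monotonicity inequality of [13]. It does not use the equation.

**Lemma 2.7 (Sharp inequality for cross-sections).** *Consider a smooth configuration on $\overline{B_{2r}}\times[0,t]\subset\mathbb R^k\times\mathbb R$, with coordinates $(y,s)$. Let $e(y,s)$ be the energy density of its restriction to time $s$, and put*

$$q=\varepsilon^{2-k}\Big(|\nabla_su|^2+\varepsilon^2\sum_j|F_{sj}|^2\Big).$$

*Suppose that the restriction to $s=0$ extends to a member of $\mathcal C$ whose energy outside $B_r$ is at most $\beta$. Then for every $\theta>0$, with $K(s)=(1+\frac{s}{\theta r})^{k-1}$,*

$$\sigma\le\int_{B_{2r}}e(y,t)\,dy+4K(t)\beta+\frac1r\int_0^tK(t-s)\int_{B_{2r}\setminus B_r}\Big(\frac e\theta+\frac\theta2q\Big)dy\,ds .$$

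A last lemma verifies (C) for well-prepared data.

**Lemma 2.8 (Completion).** *Let $0<\varepsilon\le\rho$, and let $U$ be smooth on $\overline{B_\rho}\subset\mathbb R^k$, with charge $\alpha$ and $\varepsilon|\nabla_Au|\le M$ on $\partial B_\rho$. Then $U$ extends to a member of $\mathcal C$ with*

$$\int_{\mathbb R^k\setminus B_\rho}e\,dy\le C\rho\int_{\partial B_\rho}e_\varepsilon(U)\,d\mathcal H^{k-1},$$

*where $C$ is independent of $\varepsilon$, $\rho$ and $U$. Outside $B_{\rho+2\varepsilon}$ the extension is invariant under dilations and satisfies $u\in\mathcal M$ and $\nabla_Au=0$.*

## 3 Proofs of the lemmas and the main result

### 3.1 Proof of the lemmas

*Proof of Lemma 2.5.* We have $\partial_t\nabla_ju=\nabla_j\partial_tu+(\partial_tA_j)u$ and $\partial_tF_{jl}=\nabla_j\partial_tA_l-\nabla_l\partial_tA_j$. Inserting these in $\partial_te$ and using (2.1) gives the first identity.

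For the second, the relation $[\nabla_j,\nabla_i]u=F_{ji}u$ and the Bianchi identity yield

$$\langle\nabla_ju,\nabla_j\nabla_iu\rangle=\tfrac12\partial_i|\nabla_Au|^2-\langle J_l,F_{il}\rangle,\qquad\langle F_{jl},\nabla_jF_{il}\rangle=\tfrac12\partial_i|F|^2 .$$

Also $\partial_iW(u)=\langle W'(u),\nabla_iu\rangle$, because $W$ is invariant. Hence

$$\varepsilon^{k-2}(\partial_jS_{ij}-\partial_ie)=\langle\nabla_j\nabla_ju-\varepsilon^{-2}W'(u),\nabla_iu\rangle+\langle\varepsilon^2\nabla_jF_{jl}-J_l,F_{il}\rangle,$$

and (2.1) gives the claim. ∎

*Proof of Lemma 2.6.* Along the curve $\gamma_t(p)$, solve the linear equation

$$\dot y=-\sum_i(\partial_{\tau_i}H\cdot y)\tau_i,\qquad y(0)\in N_p\Gamma_0 .$$

A transported tangent vector $\tau=d\gamma_t(\tau_0)$ satisfies $\dot\tau=\partial_\tau H$. Therefore $\frac d{dt}(y\cdot\tau)=0$, and $y$ remains normal. Since $\dot y$ is tangent, $|y|$ is constant. So $R_t(p)\colon y(0)\mapsto y(t)$ is a linear isometry, and $\gamma_t(p)+y(t)$ is an integral curve of $V$.

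The flow of $V$ thus preserves $d$ and the Lebesgue measure on normal discs. It changes the area element of $\Gamma_t$ at the rate $-|H|^2$. Since $\eta\,dx=(1+|y|^2)\,dy\,d\mathcal H(p)$, this proves (2.9).

By (2.7), the vector $\partial_\nu V=-\sum_i(\partial_{\tau_i}H\cdot\nu)\tau_i$ is tangent. On $\Gamma_t$ we also have $\partial_\tau V=\partial_\tau H$, so $\tau\cdot\partial_\nu V+\nu\cdot\partial_\tau V$ vanishes there. This gives (2.10). Finally, $\eta V=H=\nabla\eta$ on $\Gamma_t$, which gives (2.11). ∎

*Proof of Lemma 2.7.* Together with the extension at time zero, we have a configuration on

$$\big(\overline{B_{2r}}\times[0,t]\big)\cup\big(\mathbb R^k\times\{0\}\big).$$

Fix $\rho\in(r,2r)$, and put $\ell=t/\theta$ and $\hat y=y/|y|$. Define a Lipschitz map from $\mathbb R^k$ into this set by

$$Y(y)=\begin{cases}(y,\,t),&|y|\le\rho,\\ \big(\rho\hat y,\ t-\theta(|y|-\rho)\big),&\rho\le|y|\le\rho+\ell,\\ \big((\rho+2(|y|-\rho-\ell))\hat y,\ 0\big),&\rho+\ell\le|y|\le\rho+2\ell,\\ (y,\,0),&|y|\ge\rho+2\ell .\end{cases}$$

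The pull-back of the configuration under $Y$ is piecewise smooth. It agrees with the given member of $\mathcal C$ outside a compact set. So it belongs to $\mathcal C$, and its energy is at least $\sigma$. We bound this energy region by region.

The ball $B_\rho$ contributes at most $\int_{B_{2r}}e(y,t)\,dy$.

In the shell $\rho<|y|<\rho+\ell$, the differential of $Y$ maps the radial unit vector to $-\theta\partial_s$ and contracts the angular directions. The energy density is therefore at most $(e+\frac{\theta^2}2q)\circ Y$. We substitute $s=t-\theta(|y|-\rho)$ and note that $(|y|/\rho)^{k-1}\le K(t-s)$. The shell thus contributes at most

$$\int_0^tK(t-s)\int_{\partial B_\rho}\Big(\frac e\theta+\frac\theta2q\Big)d\mathcal H^{k-1}ds .$$

The region $|y|>\rho+\ell$ is mapped bijectively onto the exterior of $B_\rho$ at time zero. The radial direction is stretched by a factor $1$ or $2$, and the angular directions by a factor between $\rho/(\rho+\ell)$ and $1$. So the density grows by a factor of at most $4$, and the Jacobian is at least $1/K(t)$. This region contributes at most $4K(t)\beta$.

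Adding the three bounds and averaging over $\rho\in(r,2r)$ proves the lemma. ∎

*Proof of Lemma 2.8.* Extend $(u,A)$ outside $B_\rho$ by pull-back under $y\mapsto\rho\hat y$, and put $v=\pi(u)$ there. Equivariance gives $|\nabla_Av|\le C|\nabla_Au|$.

Because $\mathcal M$ is an orbit, the map $X\mapsto Xv$ sends $\mathfrak g$ onto $T_v\mathcal M$. Its pseudo-inverse $\Theta_v$ depends smoothly and equivariantly on $v$. The $\mathfrak g$-valued form $a=\Theta_v\nabla_Av$ satisfies $a_jv=\nabla_jv$ and

$$\nabla_ja_l-\nabla_la_j=(\nabla_j\Theta_v)\nabla_lv-(\nabla_l\Theta_v)\nabla_jv+\Theta_v(F_{jl}v).$$

Hence $|a|\le C|\nabla_Au|$ and $|d_Aa|\le C(|\nabla_Au|^2+|F|)$.

Let $\chi_1$ and $\chi_2$ be radial functions that rise linearly from $0$ to $1$ on $[\rho,\rho+\varepsilon]$ and on $[\rho+\varepsilon,\rho+2\varepsilon]$ respectively, and are constant otherwise. Define

$$u'=u+\chi_1(v-u),\qquad A'=A-\chi_2a .$$

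In the first layer, $|\nabla_{A'}u'|\le C(|\nabla_Au|+\varepsilon^{-1}|u-v|)$ and $W(u')+|u-v|^2\le CW(u)$. Beyond it, $u'=v$ and $\nabla_{A'}u'=(1-\chi_2)\nabla_Av$. Using $\varepsilon|\nabla_Au|\le M$, we also get

$$\varepsilon|F_{A'}|\le C\big(\varepsilon|F|+|\nabla_Au|\big).$$

So the density in both layers is at most $Ce_\varepsilon(U)(\rho\hat y)$.

Outside $B_{\rho+2\varepsilon}$ only the curvature contributes, and it is the pull-back of a 2-form on the sphere. The density there is at most $C(\rho/|y|)^4e_\varepsilon(U)(\rho\hat y)$. This is integrable because $k\le3$, and the estimate follows. ∎

### 3.2 Proof of the localized energy inequality, Proposition 2.4

We test the first identity in (2.8) with $\eta$ and the second with $\eta V$:

$$\frac d{dt}\int\eta e=\int\partial_t\eta\,e-\eta|\dot U|^2-\langle\dot U,D_{\nabla\eta}U\rangle,$$

$$0=\int e\operatorname{div}(\eta V)-\eta\nabla V:S-\langle D_VU,D_{\nabla\eta}U\rangle-\eta\langle\dot U,D_VU\rangle .$$

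Add these, substitute $\dot U=Z-D_VU$, and use $\frac d{dt}\mathcal H(\Gamma_t)=-\int_{\Gamma_t}|H|^2$. The result is

$$\frac{d}{dt}\mathcal E+\int\eta|Z|^2\,dx=I_1+I_2+I_3, \tag{3.1}$$

where

$$I_1=\int\big(\partial_t\eta+\operatorname{div}(\eta V)\big)e\,dx+\sigma\int_{\Gamma_t}|H|^2d\mathcal H,$$

$$I_2=-\int\eta\nabla V:S\,dx,\qquad I_3=\int\langle Z,D_{\eta V-\nabla\eta}U\rangle\,dx .$$

On $\{d\ge2r\}$ we have $e=r^{-2}\phi e$. That region therefore contributes at most $C\mathcal F$ to $I_1$ and $I_2$.

**Analysis of $I_1$.** By (2.9), the tube $\{d<2r\}$ contributes

$$-\int_{\Gamma_t}|H|^2\int_{|y|<2r}(1+|y|^2)\,e\,dy\,d\mathcal H=-\int_{\Gamma_t}|H|^2\mu\,d\mathcal H+O(\mathcal F).$$

Hence $|I_1|\le C\int_{\Gamma_t}|\mu-\sigma|\,d\mathcal H+C\mathcal F\le C\mathcal F$.

**Analysis of $I_2$.** Since $S$ is symmetric, only the symmetric part of $\nabla V$ matters. By (2.10), its normal-normal block vanishes and its mixed block is $O(d)$. With (2.3) we obtain, in the tube,

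$$|\nabla V:S|\le C(e-e^\perp)+Cd\sqrt{e(e-e^\perp)}\le C(e-e^\perp)+C\phi e .$$

Hence $|I_2|\le C\mathcal F$.

**Analysis of $I_3$.** By (2.11), $|\eta V-\nabla\eta|^2\le C\phi$ on all of $\mathbb T^n$. By (2.3) and Young's inequality,

$$|I_3|\le\frac12\int\eta|Z|^2dx+C\mathcal F .$$

**Conclusion.** Put $\mathcal D(t)=\int_0^t\int|Z|^2\,dx\,ds$. Integrating (3.1) gives

$$\mathcal E(t)+c\,\mathcal D(t)\le\mathcal E(0)+C\int_0^t\mathcal F\,ds. \tag{3.2}$$

It remains to bound $\mathcal E$ from below. In normal coordinates,

$$\mathcal E=\int_{\Gamma_t}(\mu-\sigma)\,d\mathcal H+\int_{\{d<2r\}}\frac{e-e^\perp+d^2e}{g}\,dx+\int_{\{d\ge2r\}}\eta e\,dx .$$

Since $|\mu-\sigma|=\mu-\sigma+2(\sigma-\mu)_+$, this shows

$$\mathcal E\le C\mathcal F,\qquad c\,\mathcal F\le\mathcal E+2\int_{\Gamma_t}(\sigma-\mu)_+\,d\mathcal H. \tag{3.3}$$

Fix $p\in\Gamma_0$. View $A$ as a connection on space-time with zero time component, and pull the solution back under

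$$(y,s)\mapsto\big(\gamma_s(p)+R_s(p)y,\ s\big).$$

By Lemma 2.6, the pull-back has energy density $e^\perp$ at each time, and $\partial_s$ corresponds to $\partial_t+V\cdot\nabla$. Thus $\nabla_su=\partial_tu+\nabla_Vu$ and $F_{sj}=\partial_tA(\nu_j)+F(V,\nu_j)$, where $(\nu_j)$ is an orthonormal normal frame. Up to the scaling factors these are components of $Z$, so $q\le|Z|^2$.

By (C), Lemma 2.7 applies to this pull-back. We integrate its conclusion over $p$, noting three facts:

- The area elements of the $\Gamma_s$ are mutually comparable, and $dx$ is comparable to $dy\,d\mathcal H$.
- On the annuli, $e^\perp\le r^{-2}\phi e$.
- We have $K(s)\le1+C_\theta s$ on $[0,T]$, and $\int_0^t(t-s)\mathcal D'(s)\,ds=\int_0^t\mathcal D\,ds$.

We obtain

$$\int_{\Gamma_t}(\sigma-\mu)_+\,d\mathcal H\le C\theta\,\mathcal D(t)+C_\theta\Big(\int_{\Gamma_0}\beta\,d\mathcal H+\int_0^t(\mathcal F+\mathcal D)\,ds\Big), \tag{3.4}$$

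with $C$ independent of $\theta$. Now combine (3.2), (3.3) and (3.4), choosing $\theta$ so small that the term $C\theta\mathcal D(t)$ is absorbed. This gives

$$\mathcal F(t)+\mathcal D(t)\le C\Big(\mathcal E(0)_++\int_{\Gamma_0}\beta\,d\mathcal H\Big)+C\int_0^t(\mathcal F+\mathcal D)\,ds .$$

Gronwall's lemma completes the proof. ∎

### 3.3 Proof of the main result, Theorem 2.3

*Step 1: The excess.* For each $p\in\Gamma_0$, choose $\rho\in(2r,3r)$ with

$$\int_{\partial B_\rho}e^\perp\le\frac1r\int_{B_{3r}\setminus B_{2r}}e^\perp .$$

Lemma 2.8 then gives (C) with $\beta(p)=C\int_{B_{3r}\setminus B_r}e^\perp dy$. In particular, $\int_{\Gamma_0}\beta\le C\int\phi\,e(\cdot,0)$. Proposition 2.4 yields

$$\mathcal F(t)+\mathcal D(t)\le C\Big(\mathcal E(0)_++\int\phi\,e(\cdot,0)\,dx\Big). \tag{3.5}$$

By (3.3), the right-hand side is at most $C\mathcal F(0)$, which proves (2.4). It also tends to zero by Definition 2.2, since $\eta$ and $\phi$ are continuous and equal $1$ and $0$ on $\Gamma_0$. Taking $t=0$ shows that $\mathcal F(0)\to0$.

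*Step 2: The energy measures.* Assume $\mathcal F(0)\le1$. Then $\int e\le C(\sigma+\mathcal F)\le C$. Up to an error $C\|\zeta\|_\infty\mathcal F$, the difference in (2.5) equals

$$\int_{\{d<2r\}}\Big(\zeta(x)-\frac{\zeta(p)}{g}\Big)e^\perp dx+\int_{\Gamma_t}\zeta\,(\mu-\sigma)\,d\mathcal H .$$

The bracket is at most $C\|\zeta\|_{C^{0,1}}d$. By Cauchy–Schwarz, $\int_{\{d<2r\}}d\,e\le C\sqrt{\mathcal F}$. This proves (2.5).

*Step 3: The stress tensor.* Let $\|B\|_{C^1}\le1$. Let $\chi$ be a smooth function of $d$ that equals $1$ for $d\le r$ and is supported in $\{d<2r\}$. Put $\xi=\chi By$. Then $|\xi|\le C\sqrt\phi$ and $\nabla\xi=\chi B(\mathrm{Id}-P)+O(\sqrt\phi)$. By (2.3), $|SP|\le C\sqrt{e(e-e^\perp)}$. Therefore

$$\int B:(e\,\mathrm{Id}-S)=\int\nabla\xi:(e\,\mathrm{Id}-S)+\int\chi\,(B:P)\,e+O(\sqrt{\mathcal F}).$$

By (2.8), the first integral on the right equals $\int\langle\dot U,D_\xi U\rangle$. Since $\iint|\dot U|^2\le\int e(\cdot,0)\le C$, its time integral is $O(\sqrt{\mathcal F(0)})$. Applying (2.5) to the second integral gives (2.6).

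The last assertion of the theorem is Lemma 5.1. ∎

## 4 Other variants

### 4.1 The magnetic flux

For (1.2), with winding number $N\ne0$, consider the closed 2-form

$$\omega=F+d\langle iu,\nabla_Au\rangle,\qquad\omega_{jl}=(1-|u|^2)F_{jl}+2\langle i\nabla_ju,\nabla_lu\rangle .$$

Orient the normal planes so that the data wind $N$ times, and transport this orientation by $R_t$. Let $(\nu_1,\nu_2)$ be an oriented orthonormal normal frame.

**Proposition 4.1.** *In the setting of Theorem 2.3, with $\mathcal F(0)\le1$, every Lipschitz 2-form $X$ satisfies*

$$\Big|\int\langle X,\omega\rangle\,dx-2\pi N\int_{\Gamma_t}X(\nu_1,\nu_2)\,d\mathcal H\Big|\le C\|X\|_{C^{0,1}}\sqrt{\mathcal F(0)} .$$

*Proof.* With $\chi$ as in Step 3, put $Q(p,t)=\int\chi\,\omega(\nu_1,\nu_2)\,dy$, integrated over the normal disc at $\gamma_t(p)$.

The extension in (C) has total flux $2\pi N$ by Stokes' theorem, and $|\omega|\le Ce$. Hence $|Q(p,0)-2\pi N|\le C\beta(p)$.

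The form $\omega$ is also closed in space-time, and $|\omega(\partial_t+V,\nu_j)|\le C|Z|\sqrt e$. Integrating by parts on the moving disc gives

$$|\partial_tQ|\le C\int_{r<|y|<2r}|Z|\sqrt e\,dy .$$

By (3.5), it follows that $\int_{\Gamma_0}|Q(\cdot,t)-2\pi N|\,d\mathcal H\le C\mathcal F(0)$.

Finally, every component of $\omega$ with a tangential index is bounded by $C\sqrt{e(e-e^\perp)}$. The claim now follows as in Step 2. ∎

### 4.2 Pinning

Let $b>0$ be a smooth function on $\mathbb T^n$. Consider the gradient flow of $\int b\,e$ in the $b$-weighted metric:

$$b\,\partial_tu=\nabla_j(b\nabla_ju)-\varepsilon^{-2}b\,W'(u),\qquad\varepsilon^2b\,\partial_tA_l=\varepsilon^2\nabla_j(bF_{jl})-bJ_l .$$

Then Proposition 2.4, and with it (2.4) and (2.5), hold for smooth solutions if $\Gamma_t$ moves with normal velocity

$$H_b=H-(\mathrm{Id}-P)\nabla\log b .$$

To see this, replace $H$ by $H_b$ in the definition of $V$, and set

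$$\eta=b(p)\,\frac{1+d^2}{g},\qquad\mathcal E=\int\eta e\,dx-\sigma\int_{\Gamma_t}b\,d\mathcal H .$$

The conservation laws become

$$b\,\partial_te=\partial_j\big(b\langle\dot U,D_jU\rangle\big)-b|\dot U|^2,\qquad\partial_j(bS_{ij})-b\,\partial_ie=b\langle\dot U,D_iU\rangle .$$

Testing them with $\eta/b$ and $\eta V/b$ gives (3.1) with two changes. In $I_1$, the factor $|H|^2$ becomes $b|H_b|^2$. In $I_3$, the field $\nabla\eta$ becomes $\nabla\eta-\eta\nabla\log b$.

The latter field equals $bH_b=\eta V$ on $\Gamma_t$, so (2.11) persists. The measure $b\,d\mathcal H$ changes at the rate $-|H_b|^2$, so (2.9) holds with $H_b$ in place of $H$. Property (2.10) and Lemma 2.7 are unaffected. The rest of the proof is the same, with $b\,d\mathcal H$ in place of $d\mathcal H$ in (3.3).

### 4.3 Prasad–Sommerfield monopoles

The proof of Proposition 2.4 uses only that $W\ge0$ is invariant and that $\mathcal C$ is stable under compactly supported modifications. It therefore applies to $G=SU(2)$, $k=3$ and $W\equiv0$, the model studied in [16].

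Let $U_*$ be the Prasad–Sommerfield monopole [9], and let $\mathcal C$ consist of the compactly supported modifications of $U_*(\cdot/\varepsilon)$. Bogomolny's inequality gives $\sigma=\int e_1(U_*)$, and we have $e_1(U_*)\le C|y|^{-4}$.

Take the data $(\Psi/\varepsilon)^*U_*$ of Section 5.1, with $2r\le r_0$. They satisfy (C) with $\beta\le C\varepsilon$, and $\mathcal E(0)\le C\varepsilon$. Hence $\mathcal F(t)\le C\varepsilon$ while the solution is smooth. By Steps 2 and 3, estimates (2.5) and (2.6) hold with an error $O(\sqrt\varepsilon)$.

## 5 Appendix

### 5.1 Construction of initial conditions

Suppose that $\Gamma_0=f^{-1}(0)$, where $0$ is a regular value of a smooth map $f\colon\mathbb T^n\to\mathbb R^k$. Links in a ball of $\mathbb T^3$ have this form because they bound Seifert surfaces. Closed curves in a ball of $\mathbb T^4$ have this form because they are isotopic to a round circle.

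Let $O(p)\colon N_p\Gamma_0\to\mathbb R^k$ be the orthogonal factor in the polar decomposition of $df(p)$. Then $f(p+y)\cdot O(p)y\ge c|y|^2$ for small $y$. Interpolating with a cut-off, we obtain a smooth map $\Psi$ that vanishes only on $\Gamma_0$ and equals $O(p)y$ on some tube $\{d<r_0\}$.

Given $\delta>0$, choose a smooth $U\in\mathcal C$ with $\int e_1(U)\le\sigma+\delta$. Since the energy is finite, there are arbitrarily large $\rho$ for which $\rho\int_{\partial B_\rho}e_1(U)$ is arbitrarily small. Apply Lemma 2.8 with $\varepsilon=1$ at such a radius and mollify. This produces a smooth $U\in\mathcal C$ with energy at most $\sigma+2\delta$ such that, outside a ball,

$$u\in\mathcal M,\qquad\nabla_Au=0,\qquad e_1(U)\le C_U|y|^{-4}.$$

Put $U^0_\varepsilon=(\Psi/\varepsilon)^*U$. On $\{d<r_0\}$, the map $d\Psi$ is an isometry in the normal directions and is $O(d)$ in the tangential ones. Hence

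$$e^\perp=\varepsilon^{-k}e_1(U)(Oy/\varepsilon),\qquad e-e^\perp\le Cd^2e^\perp .$$

Outside this tube, $e\le C_U\varepsilon^{4-k}$. For small $\varepsilon$, condition 1 of Definition 2.2 holds and

$$\mathcal F(0)\le C\delta+C_U\,\varepsilon^{4-k}.$$

Letting $\delta\to0$ slowly as $\varepsilon\to0$ gives $\mathcal F(0)\to0$. Condition 2 then follows as in Step 2.

If $U$ is a minimizer with exponentially decaying energy density, one can use it directly and obtains $\mathcal F(0)\le C\varepsilon^2$.

### 5.2 Global smooth solutions

**Lemma 5.1.** *Suppose that $W'(v)\cdot v\ge0$ for large $|v|$, and that $G$ is abelian or $n=3$. Then every smooth initial configuration gives rise to a smooth solution of (2.1) on $[0,\infty)$.*

*Proof.* The argument is standard; compare [15] for $\lambda=1$. Short-time existence follows from DeTurck's trick, as for the Yang–Mills flow [18]. We derive bounds on a bounded time interval, with constants that may depend on $\varepsilon$ and the data.

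The identity

$$(\partial_t-\Delta)\tfrac12|u|^2=-|\nabla_Au|^2-\varepsilon^{-2}W'(u)\cdot u$$

and the maximum principle show that $u$ is bounded. Differentiating (2.1) gives

$$(\partial_t-\Delta_A)\nabla_lu=2F_{lj}\nabla_ju-\varepsilon^{-2}\big(J_lu+W''(u)\nabla_lu\big),\qquad(\partial_t-\Delta_A)F=F*F-\varepsilon^{-2}d_AJ .$$

Here $|d_AJ|\le C(|\nabla_Au|^2+|F|)$, and the quadratic term $F*F$ is absent if $G$ is abelian.

Suppose $G$ is abelian. For a large constant $C'$, the function $h=\sqrt{1+|F|^2}+C'|u|^2$ satisfies $(\partial_t-\Delta)h\le Ch$. So $F$ is bounded. Then $(\partial_t-\Delta)|\nabla_Au|^2\le C|\nabla_Au|^2$, and $\nabla_Au$ is bounded too.

Suppose $n=3$. The function $h=1+|F|^2+|\nabla_Au|^2$ satisfies $(\partial_t-\Delta)h\le Ch^{3/2}$, and $\int h\le C$ because the energy decreases. Let $m$ be the maximum of $h$ up to some time, attained at time $t_0$. If $t_0\le m^{-1/2}$, the maximum principle gives $m\le C\max h(\cdot,0)$. Otherwise, comparison with the heat equation on $[t_0-m^{-1/2},t_0]$ gives $m\le Cm^{3/4}$. In both cases $h$ is bounded.

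The equations for the higher covariant derivatives of $(\nabla_Au,F)$ are linear in the terms of top order. By induction and the maximum principle, all these derivatives are bounded. By (2.1), so are $\partial_tu$, $\partial_tA$ and their covariant derivatives. The solution therefore has a smooth limit at any finite time and can be continued. ∎
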